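\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\D}{\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Failure of Prandtl's square root law for Navier-Stokes in the half plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Prandtl's theory, the thickness of a boundary layer, its energy, its dissipation and its drag are all of order $\nu^{1/2}$. The known instabilities of Prandtl layers destroy the pointwise expansion, but do not affect this law. We prove that the law itself fails, for a uniform stream along a flat wall in two dimensions. We construct smooth solutions of the Navier-Stokes equations, with forces smaller than any power of $\nu$ in any $C^k$ norm, which start from a layer thinner than $\nu^{1/2}$ and of energy $o(\nu^{1/2})$. In a vanishing time, all four quantities exceed $\nu^{1/4+\eta}$, where $\eta>0$ is arbitrary. In particular, the $L^2$ distance to the Euler flow grows from $o(\nu^{1/4})$ to almost $\nu^{1/8}$.

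The proof keeps a viscous sublayer of size almost $\nu^{3/4}$ active during almost $\nu^{-1/2}$ turnover times, by means of seven interacting vortices per period.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the vanishing viscosity limit of the two-dimensional Navier-Stokes equations
\begin{equation}\label{NS}
\D_t u^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu-\nu\Delta u^\nu=f^\nu,\qquad \nabla\cdot u^\nu=0,
\end{equation}
for $x\in\TT=\RR/2\pi\mathbb{Z}$ and $z>0$, with
\begin{equation}\label{BC}
u^\nu=0\quad\hbox{on } z=0,\qquad u^\nu\to e_1=(1,0)\quad\hbox{as } z\to\infty .
\end{equation}
The corresponding Euler flow is the uniform stream $e_1$. A bar over a function denotes its average in $x$, and $L^2$ norms are averaged in $x$ as well. The distance to the Euler flow obeys
\begin{multline}\label{relative}
\tfrac12\|u^\nu(t)-e_1\|_{L^2}^2+\nu\int_0^t\|\nabla u^\nu\|_{L^2}^2
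=\tfrac12\|u^\nu(0)-e_1\|_{L^2}^2\\
+\nu\int_0^t\overline{\D_zu_1^\nu}\,|_{z=0}+\int_0^t\langle f^\nu,u^\nu-e_1\rangle .
\end{multline}
Prandtl's theory predicts that the two terms on the left, and the drag term on the right, are of order $\sqrt\nu$. We call this the square root law. It holds whenever Prandtl's expansion is justified, for instance for analytic data \cite{SC}, for vorticity supported away from the wall \cite{Mae}, and for Gevrey perturbations of concave layers \cite{GMM}.

For data of finite regularity the expansion is unstable. This was discovered by Grenier \cite{Gr} for profiles that are unstable for Euler, and Grenier and Nguyen \cite{GN3} showed that the error then reaches order one in $L^\infty$. Profiles that are stable for Euler are destabilized by viscosity \cite{GGN}. The Green function analysis of \cite{GN1}, which is our starting point, was designed to follow this viscous instability into the nonlinear regime; see \cite{GN2}. Bian and Grenier \cite{BG} treated generic layers and described secondary instabilities. The solutions in \cite{GN3,BG}, and those near time-dependent layers in \cite{GN2}, are subject to forces of size $\nu^N$, with $N$ arbitrary.

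All these constructions stop while the perturbation has energy $O(\sqrt\nu)$. They leave open the question behind them: can the dynamics of the layer change the order of magnitude of the terms in \eqref{relative}? The general theory does not answer it. It gives criteria for convergence \cite{Kato,Kel}, and unconditional bounds that do not tend to zero with $\nu$ \cite{VY}. Two-dimensional computations disagree. Those of \cite{NWKFS} suggest a dissipation far above $\sqrt\nu$, whereas in the recent ones of Campolina and Bec \cite{CB} the square root law survives the detachment of the layer.

The aim of this paper is to prove that the law fails, by almost a factor $\nu^{-1/4}$.

\subsection{The viscous sublayer}\label{sec-heur}

A wave of length $\ell$ that travels along the wall creates a Stokes sublayer of thickness $\sqrt{\nu\ell}$. The phase shift in this sublayer produces a Reynolds stress of order $\sqrt{\nu/\ell}$, times the square of the amplitude. This is the classical source of the viscous instability \cite{Lin}. For $\ell\approx\sqrt\nu$ we find the sublayer of size $\nu^{3/4}$ of \cite{GN3,GN4}, and a drag of order $\nu^{1/4}$.

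However, a wave of this size carries a momentum of order $\sqrt\nu$ only, and soon spends it. To break the square root law we must refill the wave again and again, with momentum taken from fluid that lies much farther than one wavelength from the wall.

\subsection{Seven vortices}

Our solutions have a period slightly larger than $\sqrt\nu$. Each period contains seven concentrated vortices, in three groups.
\begin{itemize}
\item Two vortices form a K\'arm\'an \emph{street}. It travels along the wall and drives the sublayer. A small imbalance between the two circulations makes it rise and fall slowly.
\item Three single vortices, the \emph{rows}, carry the jump in velocity between the wall and the stream. The lowest stays near the street. The other two move outwards, which releases the momentum and the energy lost at the wall.
\item A small, fast dipole, the \emph{shuttle}, carries momentum between the rows and the street. It has an unstable circular orbit around each of the other vortices. A negligible force, applied while it is on such an orbit, is enough to send it to the next one.
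\end{itemize}
The shuttle meets the street only when the latter is far from the wall. Hence the wall only sees a slowly modulated travelling wave, and the sublayer can be constructed to all orders for a very long time.

Several ingredients come from elsewhere. The expansion of viscous vortices follows Gallay \cite{Ga} and Dolce and Gallay \cite{DG}. Averaging along material curves is a standard tool of wave-mean flow theory \cite{AM}. The scattering of a dipole by a vortex is classical \cite{Aref}. A light body shuttling between heavy ones appears in the noncollision singularities of celestial mechanics \cite{Xia}, and steering by tiny perturbations near unstable orbits is the idea of \cite{OGY}. We capture the shuttle by Wa\.zewski's principle. All the statements that we need are proved below.

\section{Main results}

\subsection{Failure of the square root law}

\begin{theorem}\label{theo-main}
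Let $0<\eta<\frac18$. For all small $\nu$ there are a number $\tau_\nu\in[\nu^{1/4+\eta},\nu^{1/4}]$ and a smooth solution of \eqref{NS}-\eqref{BC} on $0\le t\le1$ with the following properties.

(i) The force is supported in $z\le1$, and $\|f^\nu\|_{C^N_{t,x,z}}=O(\nu^N)$ for every $N$.

(ii) The initial vorticity is supported in $z\le\nu^{1/2-\eta}$, and
$$\|u^\nu(0)-e_1\|_{L^2}^2\le\nu^{1/2-\eta},\qquad \|u^\nu\|_{L^\infty_{t,x,z}}\le\nu^{-\eta}.$$

(iii) As $\nu\to0$, uniformly for $\nu^{1/4-\eta}\le t\le1$,
$$\nu\int_0^t\overline{\D_zu_1^\nu}\,|_{z=0}\sim\tau_\nu t,\qquad
\nu\int_0^t\|\nabla u^\nu\|_{L^2}^2\sim\tfrac34\tau_\nu t,\qquad
\|u^\nu(t)-e_1\|_{L^2}^2\sim\tfrac12\tau_\nu t .$$

(iv) For the same times, $\overline{u_1^\nu}(t,z)\le\frac34$ whenever $\nu^{1/2-\eta}\le z\le2\tau_\nu t$.
\end{theorem}

Here $\sim$ means that the ratio tends to one. By scaling, the initial layer can be placed strictly inside Prandtl's.

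\begin{corollary}\label{cor-main}
For any $\eta>0$ there are times $T^\nu\to0$ and smooth solutions of \eqref{NS}-\eqref{BC} on $[0,T^\nu]$, with forces as in (i), whose initial vorticity is supported in a layer of thickness $o(\sqrt\nu)$, and such that
$$\|u^\nu(0)-e_1\|_{L^2}=o(\nu^{1/4}),\qquad \|u^\nu(T^\nu)-e_1\|_{L^2}\ge\nu^{1/8+\eta}.$$
Moreover, the dissipation and the drag on $[0,T^\nu]$, and the final thickness in the sense of (iv), exceed $\nu^{1/4+\eta}$.
\end{corollary}

\begin{remark}
\textup{These solutions still converge to $e_1$ in $L^2$, so Kato's problem remains open. The forces are $O(\nu^\infty)$, but not zero. The initial layer consists of vortices, and we do not claim that it arises from a small perturbation of a shear flow. The exponent $\frac14$ is the natural limit of the mechanism in Section \ref{sec-heur}, since vortices closer than $\sqrt\nu$ diffuse into each other within a vanishing time.}
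\end{remark}

\subsection{Scaling and the vortex system}

Let $K\ge30$ be a large absolute constant, fixed in Section \ref{sec-red}, and let $a>0$ be small in terms of $K$ and $\eta$. We set
$$\eps=\nu^a,\quad M=\log^2\nu,\quad \delta=\eps^K,\quad \kappa=\eps^{3/4},\quad c=\tfrac94,\quad\gamma=5,\quad g=\frac{\eps^2}{4cM},$$
$$U_+=3-g,\qquad \ell^{-1}=\Big\lfloor\frac{\delta}{2\sqrt\nu}\Big\rfloor,\qquad \mu=\frac{U_+\nu}{\ell},\qquad t_0=\frac{\delta^2}{\mu}.$$
We write $A\approx B$ when the ratio is bounded above and below. Thus $\mu\approx\delta\sqrt\nu$. We shall construct a solution $u$ on $\TT\times\RR_+$, with viscosity $\mu$ and limit $U_+e_1$ at infinity, for $2\le t\le t_0/2$. Then
\begin{equation}\label{scaling}
u^\nu(t,x,z)=\frac1{U_+}\,u\Big(2+\frac{t}{U_+\ell},\frac x\ell,\frac z\ell\Big)
\end{equation}
is defined for $0\le t\le 1$, because $(U_+\ell)^{-1}\le t_0/4$. From now on we work in the scaled variables.

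We write $X=x+iz$, $u=\nabla^\perp\psi=(\D_z\psi,-\D_x\psi)$ and $\omega=\Delta\psi$. The kernel
$$\mathsf G(X,X')=\log\Big|2\sin\frac{X-X'}2\Big|+\frac{z+z'}2-\log\big|1-e^{i(x-x')-z-z'}\big|$$
is symmetric, its Laplacian is $2\pi$ times the Dirac mass at $X'$, and
\begin{equation}\label{Gexp}
\mathsf G(X,X')=z'-2\sum_{k\ge1}\frac{\sinh kz}{k}e^{-kz'}\cos k(x-x')\qquad\hbox{for } z<z'.
\end{equation}
So $\gamma_j\mathsf G(\cdot,X_j)$ is the stream function of a point vortex, whose mean velocity is $0$ below $X_j$ and $\gamma_j$ above. We take seven centers $X_j=x_j+iz_j$, with strengths
$$\gamma_1=\gamma-g,\quad\gamma_2=-\gamma,\qquad\gamma_3=\gamma_4=\gamma_5=1,\qquad\gamma_6=-\gamma_7=\kappa .$$
These are the street, the rows and the shuttle. The point vortex system is $\dot X_j=V_j:=\gamma_j^{-1}\nabla_j^\perp H$. It conserves
$$H=\frac12\sum_{j,k}\gamma_j\gamma_k\mathsf G(X_j,X_k),\qquad P=\sum_j\gamma_jz_j,$$
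where the first term of $\mathsf G$ is omitted when $j=k$. We denote by $H_s,P_s$ the same sums restricted to the street. The influence of the wall on the street is given by
$$W=\sum_{k\ge1}\frac1{2k}\big|\gamma_1e^{ikX_1}+\gamma_2e^{ikX_2}\big|^2 .$$
Define $\beta_*>0$ by $(\gamma-g)\tanh(\beta_*/2)=2c+g$, and write
$$X_2-X_1=\pi+\xi+i(\beta_*+\beta),\qquad Y=\tfrac12(X_6+X_7),\qquad X_6-X_7=-i\kappa p,$$
with $p=p_1+ip_2$. Given a constant $C_*$, a configuration is \emph{admissible} if
\begin{itemize}
\item[(A1)] $|\xi|+|\beta|+e^{-z_1}\le C_*\eps$ and $z_1\le5M$;
\item[(A2)] $z_3$, $z_4-z_3$ and $z_5-z_4$ exceed $\frac34M^2$, and all $z_j\le\delta/\sqrt\mu$;
\item[(A3)] $C_*^{-1}\le|p|\le C_*$, and $Y$ is at distance at least $C_*^{-1}$ from $X_1,\dots,X_5$. Its height is at least $2M$, and at least $M^2/2$ whenever $z_1\le\frac52M$.
\end{itemize}
On this set, in the variables $(X_1,\dots,X_5,Y,p)$, the vector field $V$ is bounded with all its derivatives, uniformly in $\nu$.

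\subsection{Reduction to a delay equation}

A \emph{pulse} is a term $\alpha\chi(t-t_1)\,\mathbf e(Y-X_j,p)$ added to the equation for $(Y,p)$. Here $\alpha\ge0$ is its amplitude, and the bump function $\chi$ and the smooth field $\mathbf e$ are taken from a fixed finite list. A \emph{control} $\mathcal C$ is a sum of pulses with disjoint supports in time.

\begin{theorem}\label{theo-red}
Fix $N$ and $C_*$. There is $N'$ such that, for small $\nu$, there is an operator $\cR$ with the following properties. For initial data with $z_1=4M$, and controls with amplitudes at most $\alpha_0=\nu^{N'}$, the equation
\begin{equation}\label{delay}
\dot X_j=V_j+\cR_j[X]+\mathcal C_j
\end{equation}
has a unique smooth solution, as long as it is admissible and $t\le t_0$. The solution depends continuously on the data and the amplitudes, and does not depend on future pulses. In addition:

(i) $|\cR|\le\delta^{1/3}$. If two solutions differ only by a change $\alpha$ in one amplitude, then
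$$|\cR[X]-\cR[X']|(t)\le\delta^{1/3}\Big(\sup_{[0,t]}|X-X'|+|\alpha|\Big).$$

(ii) For $t\ge2$ there is a smooth no-slip solution $u$ of Navier-Stokes, with viscosity $\mu$ and limit $U_+e_1$, whose force is supported in $z\le2\delta/\sqrt\mu$ and is at most $\nu^N$ in $C^N$. Its vorticity in $z\ge1$ is $\sum\omega_j$, where $\omega_j$ is supported in $|X-X_j|\le2\delta/\eps$ and is a Gaussian of width $\approx\delta$ and mass $2\pi\gamma_j$, up to $O(\delta)$ in $L^1$. Moreover $|u|\le C/\delta$ and $\|u-U_+e_1\|_{L^2}^2\le C\max z_j$.

(iii) The drag $\tau=\mu\overline{\D_zu_1}|_{z=0}$ and the sublayer dissipation $D=\mu\int_0^1\overline{\omega^2}\,dz$, extended by zero for $t<2$, satisfy
\begin{equation}\label{friction}
D=2\sqrt{2c\mu}\,W+O(\eps^{11/5}\sqrt\mu),\qquad c\tau=D+O(\eps^{11/5}\sqrt\mu).
\end{equation}

(iv) The quantities $P-\int_0^t\tau$ and $H-\int_0^tD$ are constant up to $O(\delta^{1/3})$. The same holds for $P_s$ and $H_s$ on any time interval during which the shuttle is above $z=M^2/2$.

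(v) Suppose that, during some time interval, a group $S$ of vortices lies in a horizontal band at distance at least $M$ from the wall and from the other vortices. Let $\Gamma$ be its total strength, and $\Gamma_-$ the total strength below it. Then
$$\sum_{j\in S}\gamma_jX_j-\Gamma\big(\Gamma_-+\tfrac12\Gamma\big)t$$
is constant on this interval, up to $O(\delta^{1/3})$.
\end{theorem}

The point of (iv) and (v) is that the errors do not accumulate, although $t_0$ is far larger than $\delta^{-1}$. Sections \ref{sec-core}--\ref{sec-red} prove Theorem \ref{theo-red}. Sections \ref{sec-street}--\ref{sec-end} construct a solution of \eqref{delay} that remains admissible up to time $t_0/2$.

\section{Viscous vortices}\label{sec-core}

\subsection{Function spaces}

Our spaces consist of families of smooth functions, indexed by $\nu$ and by the trajectory, that satisfy a list of bounds uniformly. Time derivatives are measured with weights. Given an integer $s\ge0$ and a function $\lambda(t)\in[\eps,1]$, we set
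\begin{equation}\label{weights}
w_n=\lambda^{\min(n,s)}\eps^{-(n-s)_+},\qquad w_n^{bl}=\eps^{\min(n,s)}\eps^{(n-s)_+/2}.
\end{equation}
Both sequences satisfy $w_nw_m\le w_{n+m}$. Hence the bounds $|\D_t^nf|\le C_nw_n$, $n\ge0$, are preserved by products and by composition with smooth functions. One time derivative costs at most $\eps^{-1}$ with the weights $w_n$, and gains at least $\eps^{1/2}$ with the weights $w_n^{bl}$.

A map $F:\mathcal X\to\mathcal Y$ between such spaces is \emph{tame} if it is causal in time, and if $f-f'\in r\mathcal X$ implies $F(f)-F(f')\in r\mathcal Y$ for every family of numbers $0<r\le1$. Bounded causal multilinear maps are tame, and so are compositions of tame maps. We use repeatedly the following observation.

\begin{lemma}\label{lem-iter}
Let $F$ be tame and $\sigma>0$. The iterates $f_{m+1}=f_0+\eps^\sigma F(f_m)$ belong to $\mathcal X$, depend tamely on $f_0$ and on any tame parameter of $F$, and solve $f=f_0+\eps^\sigma F(f)$ up to an error in $\eps^{m\sigma}\mathcal X$.
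\end{lemma}
\begin{proof}
By induction, $f_{m+1}-f_m\in\eps^{(m+1)\sigma}\mathcal X$.
\end{proof}

The spaces control all derivatives, and we only iterate finitely many times, so $F$ is allowed to lose derivatives. We call an error \emph{negligible} if, together with any prescribed number of derivatives, it can be made smaller than any prescribed power of $\nu$ by increasing $s$, $N'$ and the orders of our expansions. For instance, $e^{-M}$ is negligible.

\subsection{A vortex in an unsteady strain}

Let $\rho=\sqrt{\mu(t+t_0)}\approx\delta$. We look for the $j$-th vortex in the form
\begin{equation}\label{omegaj}
\omega_j=2\pi\gamma_j\rho^{-2}\Omega(t,y),\qquad y=(X-X_j)/\rho\in\RR^2 .
\end{equation}
Let $\{f,h\}=\nabla^\perp f\cdot\nabla h$ and $\cL=\Delta+\frac12y\cdot\nabla+1$. The vorticity equation reads
\begin{equation}\label{core}
\D_t\Omega-\frac{\cL\Omega}{t+t_0}+\frac{2\pi\gamma_j}{\rho^2}\{\Delta^{-1}\Omega+\Psi+\mathbf a\cdot y,\Omega\}=0 .
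\end{equation}
Here $2\pi\gamma_j\Psi$ is the external stream function minus its affine part at $X_j$. The vector $\mathbf a(t)$ accounts for that affine part and for $\dot X_j$.

Let $G=\frac1{4\pi}e^{-|y|^2/4}$, so that $\cL G=0$. Let $\cP$ be the space defined by the bounds $|\D_t^n\D_y^kf|\le C_{n,k}w_n\langle y\rangle^{C_{n,k}}$.

\begin{lemma}\label{lem-core}
For $\Psi\in\delta^{3/2}\cP$ there are $\Omega\in G+\delta^{3/2}G\cP$ and $\mathbf a(t)$, depending tamely on $\Psi$, which satisfy \eqref{core}, $\int\Omega=1$ and $\int y\,\Omega=0$, up to negligible errors.
\end{lemma}

\begin{proof}
Let $(r,\phi)$ be polar coordinates and $\Pi$ the angular average. To avoid secular terms in the radial part, we write
$$\Omega=e^{A}R,\qquad A=\{h,\cdot\},\qquad R=G+R_1,$$
where $R_1\in\delta^{3/2}G\cP$ is radial, $h\in\delta^{3/2}\cP$ and $\Pi h=0$. Exponentials stand for their series, truncated at a high order. Up to negligible errors, $e^{\pm A}$ are inverse to each other and preserve brackets and integrals, and
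$$e^{-A}\D_te^A=\D_t+\{h_1,\cdot\},\qquad h_1=\int_0^1e^{-\sigma A}\D_th\,d\sigma .$$
Set
$$\mathcal B=(e^{-A}\cL e^A-\cL)R,\qquad \mathcal K=e^{-A}\big(\Delta^{-1}e^AR+\Psi+\mathbf a\cdot y\big)+\frac{\rho^2h_1}{2\pi\gamma_j}.$$
For radial $R$ we have $\{\mathcal K,R\}=r^{-1}R'\,\D_\phi\mathcal K$, which has zero angular mean. Thus \eqref{core} splits into
\begin{align}
(t+t_0)\D_tR_1-\cL R_1&=\Pi\mathcal B,\label{rad}\\
\{\mathcal K,R\}&=\frac{\mu}{2\pi\gamma_j}(1-\Pi)\mathcal B .\label{nonrad}
\end{align}

We solve \eqref{rad} with $R_1(0)=0$. The operator $G^{-1}\cL G=\Delta-\frac12y\cdot\nabla$ generates the Ornstein-Uhlenbeck semigroup, which preserves polynomial bounds, and $\log(t+t_0)$ varies in an interval of bounded length. Time derivatives are read from the equation, since $t_0^{-1}\le\eps$. So the solution operator is bounded on $G\cP$. The source $\Pi\mathcal B$ has negligible integral, and it is at least quadratic in $(h,R_1)$ because $\Pi h=0$.

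Next put $q=\D_\phi h$ and $\varpi=(1-e^{-r^2/4})/(2\pi r^2)$. Then $AG=-\frac12Gq$ and $A\Delta^{-1}G=\varpi q$. We divide \eqref{nonrad} by $-G/2$ and invert $\D_\phi$. Together with the moment condition, this gives
\begin{equation}\label{lin}
\varpi q+\Delta^{-1}(\tfrac12Gq)-\mathbf a\cdot y=F,\qquad\int yGq=\mathbf m,
\end{equation}
with $\Pi F=0$. Each term of $F-(1-\Pi)\Psi$ and of $\mathbf m$ is at least quadratic in $(h,R_1,\mathbf a,\Psi)$, or contains $\rho^2\D_th/\gamma_j$, or has the factor $\mu/\gamma_j$. All these terms gain at least a factor $\eps$. By Lemma \ref{lem-iter}, it remains to invert \eqref{lin} on $\cP$.

With $\varphi=\Delta^{-1}(\frac12Gq)$ and $\mathcal V=G/(2\varpi)$, the first equation becomes
\begin{equation}\label{ell}
\Delta\varphi+\mathcal V\varphi=\mathcal V\,(F+\mathbf a\cdot y),\qquad q=\varpi^{-1}(F+\mathbf a\cdot y-\varphi).
\end{equation}
Hardy's inequality holds for functions in $\dot H^1$ with zero angular mean, and $\mathcal V$ decays rapidly. So $-\Delta-\mathcal V$ is a symmetric Fredholm operator on this space. It annihilates $\D_i\Delta^{-1}G=\varpi y_i$, $i=1,2$. The radial factor $r\varpi$ is positive, hence is the ground state on the first angular mode. The higher modes are then strictly positive, and the kernel is spanned by these two functions.

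Since $\int\mathcal V\varpi y_i^2>0$, exactly one vector $\mathbf a$ makes \eqref{ell} solvable. Adding $\varpi y_i$ to $\varphi$ subtracts $y_i$ from $q$, so the moment condition selects exactly one solution. Elliptic regularity bounds all derivatives of $\varphi$, and $q\in\cP$ follows.
\end{proof}

\section{The viscous sublayer}\label{sec-wall}

In this section we use the variables $\theta=x-ct$ and $Z=z/\sqrt\mu$, and $\D_t$ is taken at fixed $\theta$. We write $\widetilde f=f-\overline f$.

\begin{proposition}\label{prop-wall}
Let $\psi^o$ be harmonic in $0\le z\le1$, with zero mean, and vanish for $z=0$ and for $t\le1$. Assume that
$$|\D_t^n\D_{\theta,z}^k\psi^o|\le C_{n,k}\,\eps\,w_n^{bl},$$
and write $\D_z\psi^o|_{z=0}=\sum h_ke^{ik\theta}$. Then there is $\psi^w$, vanishing on the wall and depending tamely on $\psi^o$, with the following properties.

(i) The vorticity $\Delta\psi^w$ is supported in $z\le\delta/\eps$. There $\nabla\psi^w=O(1)$. Elsewhere $|\D_t^n\D_{\theta,z}^k\nabla\psi^w|\le C_{n,k}\,\delta\,w_n^{bl}e^{-z}$.

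(ii) In $z\le1$, the velocity $\nabla^\perp(\psi^o+\psi^w)$ satisfies the Navier-Stokes equations and the no-slip condition, up to negligible errors.

(iii) Its dissipation $D$, and $c$ times its drag $\tau$, are both equal to
$$\sqrt\mu\,\Big(\sum_k\sqrt{c|k|/2}\;|h_k|^2+O(\eps^{11/5})\Big).$$
\end{proposition}

The difficulty is the mean flow. It diffuses up to $Z\approx\sqrt{t_0}$, and the Reynolds stress that acts on it cannot be integrated in absolute value over such times. We shall replace the mean momentum equation by Kelvin's theorem.

\subsection{Linear estimates}

Let $Z_*=\sqrt{t_0}/\eps$, which corresponds to $z=\delta/\eps$. The space $S^m$ is defined by
$$|\D_t^n\D_\theta^l\D_Z^kf|\le C_{n,l,k}\,w_n^{bl}\langle Z\rangle^{m-k},\qquad 0\le Z\le3Z_* .$$
In the subspace $S_0^m$, these bounds hold with an additional factor $\langle Z/\sqrt{t_0}\rangle^{-i}$, for every $i$. Elements of $S_0^m$ are negligible for $Z\ge Z_*/2$, and we always cut them off so that they vanish for $Z\ge Z_*$. Let $\Delta_\mu=\D_Z^2+\mu\D_\theta^2$.

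\begin{lemma}\label{lem-linear}
The following operators are bounded, up to a factor $M$.

(a) The map from $\Omega\in S_0^{-1}$, with zero mean, to the decaying solution $\Phi\in S^1$ of $\Delta_\mu\Phi=\Omega$, $\Phi|_{Z=0}=0$.

(b) The map from $F\in S_0^{-1}$ and $h(t,\theta)\in S^0$, with zero means, to the solution $\Omega\in S_0^{-1}$ of
\begin{equation}\label{Stokes}
-c\D_\theta\Omega-\D_Z^2\Omega=F,\qquad\int_0^\infty e^{-\sqrt\mu|k|Z}\Omega_k\,dZ=h_k\quad(k\ne0).
\end{equation}

(c) The map from $F(t,Z)\in S_0^{-2}$, vanishing for $t\le1$, to the solution $\mathsf C\in S_0^0$ of $(\D_t-\D_Z^2)\mathsf C=F$ with zero initial and boundary values.
\end{lemma}

\begin{proof}
Polynomial losses in the Fourier index $k$ are harmless. For (a), the Dirichlet Green function gives $|\D_Z\Phi_k|\le\int|\Omega_k|$, and $\int_0^{Z_*}\langle Z\rangle^{-1}\le M$. Higher derivatives follow from the equation, as $\mu Z_*^2\ll1$.

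For (b), let $m_k^2=-ick$, with $\Re m_k=\sqrt{c|k|/2}$. Then
$$\Omega_k=\frac1{2m_k}\int_0^\infty e^{-m_k|Z-Z'|}F_k(Z')\,dZ'+B_ke^{-m_kZ}.$$
The integral preserves the bounds that define $S_0^{-1}$, and the constraint determines $B_k$ with a logarithmic loss.

For (c), the Dirichlet heat kernel, integrated over $0\le t\le t_0$, is at most $\min(Z,Z')$. For $Z'\le Z/2$ it is also at most $CZ'e^{-Z^2/(Ct_0)}$. This gives $|\mathsf C|\le C_iM\langle Z/\sqrt{t_0}\rangle^{-i}$. Time derivatives commute with the solution operator. Derivatives in $Z$ follow from interior estimates on parabolic cylinders of radius $Z/2$ when $Z\ge1$, and from the equation when $Z\le1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-wall}}

We write $\psi^o+\psi^w=\sqrt\mu\,\Phi$ and $\Omega=\Delta_\mu\Phi$. The unknowns are $\widetilde\Omega\in S_0^{-1}$ and the mean velocity $U\in S_0^0$, with $U|_{Z=0}=0$. Thus
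$$\Phi=\mu^{-1/2}\psi^o+\Delta_\mu^{-1}\widetilde\Omega+\int_0^ZU,\qquad\Omega=\widetilde\Omega+\D_ZU,$$
and $\mu^{-1/2}\psi^o\in\eps S^1$. The nonzero modes of the vorticity equation and of the no-slip condition are exactly \eqref{Stokes} for $\widetilde\Omega$, with
\begin{equation}\label{F}
F=-\D_t\widetilde\Omega+\mu\D_\theta^2\widetilde\Omega-\big(\D_Z\Phi\,\D_\theta\Omega-\D_\theta\Phi\,\D_Z\Omega\big)^\sim .
\end{equation}

\subsubsection*{The mean flow.}
We add an unknown $\zeta(t,\theta,q)\in S^1$, defined for $q\le2Z_*$, with zero mean and with $\zeta|_{q=0}=0$. The curves $Z=q+\zeta$ are material if
\begin{equation}\label{zeta}
c\,\zeta=\big(\Phi(t,\theta,q+\zeta)\big)^\sim+\D_\theta^{-1}\D_t\zeta .
\end{equation}
By Stokes' formula, the circulation along such a curve, divided by $2\pi$, is
$$\mathsf C=U+\mathcal Q_1,\qquad\mathcal Q_1=\overline{\int_q^{q+\zeta}\Omega\,dZ}.$$
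Let $\mathbf r=\D_tu+u\cdot\nabla u-\mu\Delta u$, computed in the frame of the wall. By Kelvin's formula, the circulation of $\mathbf r$, divided by $2\pi$, is $\D_t\mathsf C-\D_q^2U-\mathcal Q_2$, where
$$\mathcal Q_2=\overline{\D_Z\Omega(q+\zeta)-\D_Z\Omega(q)-\mu\,\D_\theta\zeta\,(\D_\theta\Omega)(q+\zeta)} .$$
We require it to vanish:
\begin{equation}\label{Kelvin}
(\D_t-\D_q^2)\mathsf C=\mathcal Q_2-\D_q^2\mathcal Q_1,\qquad\mathsf C|_{q=0}=0,\qquad U=\mathsf C-\mathcal Q_1 .
\end{equation}

For small $\zeta\in S^1$, the difference $f(q+\zeta)-f(q)=\zeta\int_0^1\D_Zf(q+\sigma\zeta)\,d\sigma$ belongs to the same class as $f$. Hence $\mathcal Q_1\in S_0^0$ and $\mathcal Q_2\in S_0^{-2}$, and both are quadratically small. The nonlinear term in \eqref{F} belongs to $S_0^{-1}$.

By Lemma \ref{lem-linear}, the system \eqref{Stokes}--\eqref{Kelvin} is now of the form treated in Lemma \ref{lem-iter}, with unknowns of size $\eps M^C$. Its leading part is triangular: $h$ determines $\widetilde\Omega$, then $\zeta=\widetilde\Phi/c$, and $U=0$. Every other term gains at least $\eps^{1/2}M^C$. We obtain a solution, up to negligible errors, with
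\begin{equation}\label{leading}
\widetilde\Omega-\sum_kh_km_ke^{ik\theta-m_kZ}\in\eps^{3/2}M^CS_0^{-1},\qquad U\in\eps^2M^CS_0^0 .
\end{equation}

The nonzero modes of the curl of $\mathbf r$ are negligible. So, up to a gradient and a negligible term, $\mathbf r=(f,0)$, with
$$f=\D_tU-\D_Z^2U-\overline{\Omega\,\D_\theta\Phi}\in S_0^0 .$$
By \eqref{Kelvin}, $\overline{f(q+\zeta)}$ is negligible. Since $f\mapsto\overline{f(q+\zeta)}-f$ gains $\eps M^C$ in $S_0^0$, iteration shows that $f$ is negligible. This proves (ii).

Above the layer, the mean velocity vanishes, and
$$\psi_k^w=-e^{-|k|z}\int_0^{Z_*}\frac{\sinh(\sqrt\mu\,kZ)}{k}\,\Omega_k\,dZ .$$
As $\sqrt\mu\int Z|\Omega_k|\,dZ=O(\sqrt{\mu t_0})=O(\delta)$, with rapid decay in $k$, we obtain (i).

\subsubsection*{Dissipation and drag.}
The formula for $D=\sqrt\mu\int\overline{\Omega^2}\,dZ$ follows from \eqref{leading}. For the drag $\tau=\sqrt\mu\,\D_ZU|_{Z=0}$, we use
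$$\D_tU=\D_Z^2U+\D_Z\Sigma+f,\qquad\Sigma=\overline{\D_Z\Phi\,\D_\theta\Phi}.$$
Integrating against $1-Z/Z_1$ on $[0,Z_1]$, with $Z_1=\eps^{-1/4}$, we get
$$\D_ZU|_{Z=0}=\frac1{Z_1}\int_0^{Z_1}\Sigma\,dZ+O(\eps^{9/4}M^C).$$
With the same error, \eqref{leading} allows us to replace $\Phi_k$ by $h_k\big(Z-(1-e^{-m_kZ})/m_k\big)$. For this function, $\Sigma$ converges exponentially fast to
$$\sum_k|h_k|^2\,\Re\frac{-ik}{m_k}=\frac1c\sum_k|h_k|^2\,\Re m_k .$$
This proves (iii). \qed

\section{Proof of the reduction theorem}\label{sec-red}

Let $\chi_1$ be a smooth cutoff, equal to $1$ on $[0,2]$ and to $0$ on $[\frac52,\infty)$. For $j=1,2$ we use the weights \eqref{weights} with $\lambda_j=\eps^{\chi_1(z_1/M)}$. For $j\ge3$ we take $\lambda_j=1$. An admissible trajectory is \emph{regular} if, for all $n\ge1$, the $n$-th derivatives of $X_j-ct$ and of $p$ are bounded by $C_nw_n$, with the corresponding weights.

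Fix a smooth kernel supported in $[\frac12,1]$, with integral one and with vanishing moments of orders $1,\dots,s$. Let $J$ and $J'$ be the convolutions in time with this kernel, at the scales $\eps$ and $\eps^{-1/2}$ respectively.

\subsubsection*{The flow attached to a regular trajectory.}
Take profiles $\Omega_j\in G+\delta G\cP$. We cut them off at $|y|=1/\eps$, normalize their integrals to one, and define $\omega_j$ by \eqref{omegaj}. Let $\psi_j=\frac1{2\pi}\int\mathsf G(\cdot,X')\omega_j(X')\,dX'$. In the frame $\theta=x-ct$ we set
$$\psi^o=J'\big[\chi_1(2z_1/M)\,(\widetilde\psi_1+\widetilde\psi_2)\big],\qquad0\le z\le1 .$$
The cutoff is supported where $\lambda_1=\eps$. By (A1) and \eqref{Gexp}, Proposition \ref{prop-wall} applies and gives $\psi^w$. We put $\psi=\sum\psi_j+\psi^w$.

Let $\psi_j^{ext}$ be $\psi$ minus the potential of $\omega_j$ in the whole plane. It is harmonic in a disc of radius $\approx\kappa$ around $X_j$. The corresponding function $\Psi$ in \eqref{core}, cut off at $|y|\approx2/\eps$, belongs to $\delta^2\eps^{-C}\cP$. Here and below, the exponent $C$ is absolute. For $j=1,2$ we have used (A3): when $\lambda_j<1$, the other vortices have a negligible effect on the street. We fix $K$ so large that $\eps^{-C}\le\delta^{-1/4}$ for all such exponents.

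Lemma \ref{lem-core} returns new profiles in $G+\delta^{3/2}G\cP$. The loop is tame and gains $\delta^{1/2}$. By Lemma \ref{lem-iter}, we may assume that the new profiles agree with the old ones up to negligible errors. Define $\cG_j[X]$ by
\begin{equation}\label{defG}
V_j+\cG_j=\frac1{2\pi\gamma_j}\int\omega_j\nabla^\perp\psi_j^{ext}\,dX .
\end{equation}
By Taylor's formula and Proposition \ref{prop-wall}(i), $\cG$ is $\delta^{3/4}$ times a tame function of the trajectory.

The first moment of \eqref{core} shows that $\mathbf a+\int\Omega\nabla\Psi$ is negligible. In other words, the vector $\mathbf a$ given by Lemma \ref{lem-core} is the one that corresponds to $\dot X_j=V_j+\cG_j$. So the error in the vorticity equation near $X_j$ is
\begin{equation}\label{residual}
(V_j+\cG_j-\dot X_j)\cdot\nabla\omega_j,
\end{equation}
up to a negligible term.

\subsubsection*{The delay equation.}
We set $\cR=J(\chi_0\cG)$, where $\chi_0(t)$ vanishes for $t\le\frac12$ and equals one for $t\ge1$. Then $\cR(t)$ only depends on the trajectory before $t-\eps/2$. Therefore \eqref{delay} is an ordinary differential equation on successive intervals of length $\eps/2$. This gives existence, uniqueness and continuous dependence, once we know that the trajectory stays regular with uniform constants.

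Assume that, up to some time,
\begin{equation}\label{boot}
|\D_t^n\cG_j|\le\delta^{1/2}\lambda_j^n,\qquad0\le n\le s .
\end{equation}
The weight $\lambda_j$ varies by a bounded factor over times of order $\eps$. Hence $|\D_t^n\cR_j|\le C_n\delta^{1/2}w_n$ for \emph{all} $n$, during one more step, with constants that do not depend on the step. Differentiating \eqref{delay}, we obtain the bounds for a regular trajectory with $\lambda=1$.

When $z_1\le\frac52M$, consider the variables $X_1-ct$, $\xi/\eps$ and $\beta/\eps$. By the choice of $\beta_*$ we have $V_1-c=O(|\xi|+|\beta|+\eps^2)$, while $V_2-V_1=O(g+e^{-2z_1})$; see \eqref{Eexact} below. In these variables the vector field of the street is thus $\eps$ times a field with bounded derivatives, up to negligible terms. This gives the bounds with $\lambda=\lambda_1$.

So the trajectory is regular during one more step, and $|\D_t^n\cG_j|\le C_n'\delta^{3/4}w_n$ there. For small $\nu$ this implies \eqref{boot}, and the induction closes.

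The first part of (i) follows. For the second part, let $m$ be the sum of $|\alpha|$ and of the suprema of $|X-X'|$ and $|\cG[X]-\cG[X']|$ on $[0,t]$. By \eqref{delay}, the $n$-th derivative of the difference of the two states is at most $C_n\kappa^{-1}\eps^{-n}m$. All our maps are also tame for the weights \eqref{weights} with $s=0$. Hence $|\cG[X]-\cG[X']|\le C\delta^{3/4}\kappa^{-1}m$, and the term in $m$ that involves $\cG$ can be absorbed.

\subsubsection*{The force.}
The vanishing moments make $\cR-\cG$ negligible for $t\ge2$, and the control is negligible as well. So \eqref{residual} is negligible. For the same reason, $\nabla(\sum\psi_j-\psi^o)$ is negligible in $z\le1$. The remaining slip $h'(t,x)$ is therefore negligible. We remove it by subtracting $z\chi_1(4z)h'$ from $\psi$, and we set $u=\nabla^\perp\psi$.

The field $\mathbf r=\D_tu+u\cdot\nabla u-\mu\Delta u$ decays exponentially in $z$. Its curl $\D_z\mathbf r_1-\D_x\mathbf r_2$ is negligible, and is supported in $z\le2\delta/\sqrt\mu$. With the pressure $\int_z^\infty\mathbf r_2$, the force is $(-\int_z^\infty\mathrm{curl}\,\mathbf r,0)$, which is negligible. The other claims in (ii) follow from the form of $\psi$; note that each core has energy $O(|\log\delta|)$.

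By \eqref{Gexp}, $|h_{\pm1}|^2=2W+O(\eps^3)$, and the other harmonics contribute $O(\eps^4)$ to the sum in Proposition \ref{prop-wall}(iii). This proves (iii).

\subsubsection*{Conservation laws.}
On $[0,2]$, (iv) follows from (i). For $t\ge2$ we use the balance laws of $u$. Up to negligible terms,
$$\frac d{dt}\int_0^\infty(U_+-\overline{u_1})\,dz=\tau,\qquad\frac d{dt}\int_0^\infty\tfrac12\big(U_+^2-\overline{|u|^2}\big)\,dz=\mu\int_0^\infty\overline{\omega^2}\,dz .$$
By Proposition \ref{prop-wall}(i), $\psi^w$ contributes $O(\delta^{1/2})$ to the two integrals on the left. After an integration by parts, these integrals are equal to
$$P+O(\delta^{1/2}),\qquad H+\frac12\sum_j\gamma_j^2\log\rho+\mathrm{const}+O(\delta^{1/2}).$$
Since $\int G^2=1/8\pi$, the $j$-th core dissipates $\gamma_j^2(1+O(\delta))/(4(t+t_0))$. This is the derivative of $\frac12\gamma_j^2\log\rho$, up to a term whose integral is $O(\delta)$. We obtain (iv) for $P$ and $H$. When the shuttle is above $M^2/2$, the stream function $\psi_1+\psi_2+\psi^w$ is by itself a solution up to negligible errors, and the same computation applies to it.

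Finally, we multiply \eqref{defG} by $\gamma_j$ and sum over $j\in S$. The gradient of the first term of $\mathsf G$ is odd, so its contributions within $S$ cancel exactly. The second term gives $\Gamma^2/2$. By \eqref{Gexp}, the other vortices give $\Gamma\Gamma_-$, and all the rest is negligible. This proves (v), and Theorem \ref{theo-red}. \qed

\section{The street and the rows}\label{sec-street}

From now on we only deal with \eqref{delay}. Let $b>0$ be a small constant, independent of $\nu$ and $N$, to be fixed in Section \ref{sec-shuttle}. The shuttle will travel with speed close to $1/b$. In estimates where $b$ is displayed, the constants do not depend on $b$. We start from
$$\xi=\beta=0,\qquad z_1=4M,\qquad z_j=(j-2)M^2\quad(j=3,4,5).$$

\subsection{Four quantities to be regulated}

Up to an additive constant, $\cE=H_s-cP_s$ is given by
\begin{equation}\label{Eexact}
\cE=-\frac{\gamma(\gamma-g)}2\log\frac{\cosh(\beta_*+\beta)+\cos\xi}{\cosh\beta_*+1}+\Big(c+\frac g2\Big)(\gamma\beta+gz_1)+W .
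\end{equation}
We take this as the definition of $\cE$. The terms linear in $\beta$ cancel, by the choice of $\beta_*$. Initially, $\cE=\eps^2+O(\eps^4)$.

The $j$-th row moves with speed $c_j=j-\frac52-g$. We define target heights $z_j^*(t)$, with $z_j^*(0)=z_j(0)$, by
\begin{equation}\label{target}
\dot z_3^*=0,\qquad\dot z_4^*+\dot z_5^*=\tau,\qquad c_4\dot z_4^*+c_5\dot z_5^*=D .
\end{equation}
For $k=3,4,5$, let $S_k$ consist of the rows $j\ge k$, and also of the shuttle when $Y$ is above the line $z=z_k-M^2/4$. We set
$$Q_k=\sum_{j\in S_k}\gamma_jz_j-\sum_{j=k}^5z_j^* .$$
The shuttle contributes $-\kappa^2p_1$ to the first sum. By Theorem \ref{theo-red}(iii)--(v), we have the following rule.

\begin{itemize}
\item[(R)] Over a time $O(\delta/\sqrt\mu)$ that contains a bounded number of flights of the shuttle, $Q_k$ varies by $O(\delta^{1/3})$, except for a jump each time the shuttle crosses the $k$-th line. The jump is $-\kappa^2p_1$ on the way up, and $\kappa^2p_1$ on the way down. Over such a time, $\cE$ varies by $O(\delta^{1/3})$ as long as the shuttle is above $M^2/2$.
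\end{itemize}

A \emph{visit} is a maximal time interval during which the shuttle is below $M^2/2$. In our solutions, visits last $O(M^2)$, are at least $1/\eps$ apart, and take place when $|z_1-3M|\le2$. We work under these conditions, and under the bootstrap assumptions
\begin{equation}\label{B}
|Q_k|\le10\kappa^2b,\qquad|\cE-\eps^2|\le\eps^{9/4},\qquad|p|\le2b .
\end{equation}
Together with the balance of $P$ and \eqref{target}, they imply
\begin{equation}\label{close}
\sum_{j=3}^5|z_j-z_j^*|+|P_s-P_s(0)|\le C\kappa^2b .
\end{equation}
Since $P_s=-\gamma(\beta_*+\beta)-gz_1$, we also have $\beta=O(\kappa^2)$.

\subsection{Motion of the street}

\begin{lemma}\label{lem-street}
Under the above assumptions, the following hold.

(i) In every time interval of length $CM/\eps$ without a visit, $z_1$ takes the value $3M$ with $\xi>0$, and also with $\xi<0$. When $|z_1-3M|\le2$, we have $|\xi|\approx\eps$.

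(ii) If $p_2$ changes by $[p_2]$ during part of a visit, then $\cE$ changes by
$$2A_0\gamma^{-1}\xi\,\kappa^2[p_2]+O(\eps^3M),$$
where $A_0\approx1$ is a positive constant.

(iii) With $\tau_0=g\sqrt{2c\mu}$, we have
\begin{equation}\label{average}
\int_0^t\tau=(1+o(1))\tau_0t+O(\sqrt\mu),\qquad\int_0^tD=(c+o(1))\tau_0t+O(\sqrt\mu),
\end{equation}
\begin{equation}\label{heights}
\begin{aligned}
z_4&=2M^2+(\tfrac14+o(1))\tau_0t+o(1),\\
z_5&=3M^2+(\tfrac34+o(1))\tau_0t+o(1).
\end{aligned}
\end{equation}
In particular, (A1) and (A2) hold strictly, if $C_*$ is large.
\end{lemma}

\begin{proof}
As $\beta^2=O(\eps^3)$, formula \eqref{Eexact} gives
\begin{equation}\label{Eapprox}
\cE=A_0\xi^2+cgz_1+W+O(\eps^3),\qquad A_0=\frac{\gamma(\gamma-g)}{4(1+\cosh\beta_*)},
\end{equation}
and $W\approx e^{-2z_1}$. The three main terms are nonnegative, and $cg=\eps^2/4M$. This proves (A1) and the last claim of (i).

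Outside visits, $\gamma_j(\dot X_j-c)=\nabla_j^\perp\cE+O(\delta^{1/3})$ for $j=1,2$. We have $\nabla_j\cE=O(\eps)$ and $(\D_{z_1}+\D_{z_2})\cE=cg-2W+O(\eps^4)$. Hence
\begin{equation}\label{bounce}
\gamma\dot z_1=2A_0\xi+O(\eps^2),\qquad\gamma\dot\xi=2W-cg+O(\eps^3).
\end{equation}
Where $A_0\xi^2\ge\eps^2/10$, the street moves vertically with speed $\approx\eps$, in the direction given by the sign of $\xi$. Elsewhere, by \eqref{Eapprox}, there are two cases. Either $W\ge\eps^2/2$, and $\xi$ increases at a rate $\approx\eps^2$; or $z_1\ge\frac72M$, and $\xi$ decreases at a rate $\approx g$. So the street goes back and forth between these two regions, in times $O(M/\eps)$. This proves (i).

During a visit, we apply Theorem \ref{theo-red}(v) to $S=\{1,2,6,7\}$. Here
$$\sum_{j\in S}\gamma_jx_j=-\gamma(\pi+\xi)-gx_1+\kappa^2p_2 .$$
So $\gamma\xi$ changes by $\kappa^2[p_2]+O(\eps^2M)$. Moreover $z_1$ changes by $O(\eps M^2)$, and $W$ is negligible. Now (ii) follows from \eqref{Eapprox}.

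Finally we integrate the second equation in \eqref{bounce}. There are at most $1+\eps t$ visits, and each contributes $O(\kappa^2)$. Therefore
$$2\int_0^tW=cgt+O(\eps+\eps^{5/2}t).$$
Since $\eps^{11/5}=o(g)$, \eqref{friction} gives \eqref{average}. By \eqref{target}, $\dot z_4^*=c_5\tau-D$ and $\dot z_5^*=D-c_4\tau$. With \eqref{close}, this gives \eqref{heights}. As $\tau_0t_0\ll\delta/\sqrt\mu$, (A2) follows.
\end{proof}

\section{The shuttle}\label{sec-shuttle}

Let $v$ be the velocity field of the point vortices $X_1,\dots,X_5$. Taylor's formula in \eqref{delay} gives
\begin{equation}\label{dipole}
\dot Y=\frac p{|p|^2}+v(Y)+O(\kappa),\qquad\dot p=-(\nabla v)^{T}p+O(\kappa),
\end{equation}
and the shuttle contributes $O(\kappa)$ to the other equations. These errors are also $O(\kappa)$ in the Lipschitz sense of Theorem \ref{theo-red}(i). In the same way,
$$H=H_s+\sum_{j=3}^5c_jz_j-\kappa^2\big(\log|p|+v(Y)\cdot p\big)+\mathrm{const}+o(\kappa^2).$$
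We combine this with the balance of $H$, and with \eqref{target}--\eqref{close}. Since $\eps^2\ll\kappa^2$, we see that
\begin{equation}\label{shuttleE}
\log(|p|/b)+v(Y)\cdot p=O(b)
\end{equation}
at all times, if this is true initially.

\subsection{Parking orbits}

Fix $j\in\{2,3,4,5\}$. Within distance $2$ of $X_j$, we set
$$Y-X_j=|\gamma_j|\,b\,re^{i\phi},\qquad p=b\hat p,$$
and we measure time in units of $|\gamma_j|b^2$. A prime denotes the derivative in this time. Let $p_r$ be the radial component of $\hat p$, and let $L$ be its angular momentum. After a reflection if $\gamma_j<0$, \eqref{dipole} becomes the Hamiltonian system of
\begin{equation}\label{Kepler}
E=\frac12\log\Big(p_r^2+\frac{L^2}{r^2}\Big)-\frac L{r^2},
\end{equation}
up to errors $O(b^2r)$ for the position and $O(b^2)$ for $\hat p$. In particular $L'=O(b^2r)$. By \eqref{shuttleE}, $E=O(b)$.

In the unperturbed system, $L$ is constant. On the level $E=0$,
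\begin{equation}\label{radial}
p_r^2=e^{2\sigma}-L\sigma,\qquad\sigma=L/r^2 .
\end{equation}
For $L=2e$ the right side is nonnegative, with a nondegenerate double zero at $\sigma=\frac12$. So there is a hyperbolic circular orbit, of radius $r_0=2\sqrt e$, on which $|\hat p|=\sqrt e<2$ and $\phi'=\D_LE=1/(4e)$. The outer branches of its stable and unstable manifolds extend to $r=\infty$. Incoming orbits with $L$ slightly larger than $2e$ turn back, and those with $L$ slightly smaller cross $r=r_0$.

Near the circular orbit we use coordinates $(a_+,a_-,E,\phi)$ that diagonalize the linearized radial motion. We orient $a_+$ so that it is positive on the outer unstable branch. For a small constant $\eta_0$, the shuttle is said to be \emph{parked} at $X_j$ when it is in the block
$$|a_+|\le\eta_0,\qquad|a_-|\le\eta_0^{3/2}.$$
There $a_\pm'=\pm\Lambda a_\pm+O(\eta_0^2+b)$, for some $\Lambda>0$, and $\phi'\approx1$. We fix $\eta_0$ first, then $b$ much smaller, and then $C_*$. Orbits enter the block transversally through $|a_-|=\eta_0^{3/2}$, and can only leave it, transversally, through $a_+=\pm\eta_0$.

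Our pulses add $\alpha\chi$ to $a_+'$, where $\chi\ge0$ has integral one and lasts one unit of the scaled time.

\subsection{Transfer between two vortices}

Let $T_3=M^2/\eps$, and $T_k=3M$ for $k=2,4,5$.

\begin{proposition}\label{prop-transfer}
Let $j,k\in\{2,3,4,5\}$ with $|j-k|=1$, and let $t_1\le t_0/2$. Suppose that, without further control, the shuttle is parked at $X_j$ during $[t_1,t_1+2M]$. Assume that at time $t_1$
\begin{equation}\label{B0}
\max_i|Q_i|\le3\kappa^2b,\qquad|\cE-\eps^2|\le\eps^{7/3},
\end{equation}
and that $|z_1-3M|\le1$ if $j=2$ or $k=2$. Choose one of the two diagonal directions that lead from the height of $X_j$ to that of $X_k$.

Then there is a pulse, starting at $t_1$, with amplitude in $[0,\alpha_0]$, which has the following effect. The shuttle leaves before $t_1+M$. It crosses the gap once, in a time $O(|z_k-z_j|)$, with $|p|=b(1+O(\sqrt b))$ and with a direction within $\pi/20$ of the chosen one. It then stays parked at $X_k$ during a time $T_k$.
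\end{proposition}

\begin{proof}
We successively restrict the amplitude $\alpha$ to smaller intervals. Each trial solution is followed only along the path described below. On this path $|p|<2b$ by \eqref{shuttleE}, and (A3) holds strictly. At most one line is crossed. By (R) and Lemma \ref{lem-street}(ii), the $Q_i$ change by at most $2\kappa^2b$, and $\cE$ by $O(\eps^{5/2})$. Hence \eqref{B} and admissibility persist by continuity.

\medskip\noindent{\bf Step 1: amplification.}
We compare the solution with the one for $\alpha=0$. The latter satisfies $|a_+|\le\eta_0/2$ on $[t_1,t_1+M]$, since otherwise it would leave the block within a bounded time.

Let $d_+$ be the difference of the coordinates $a_+$. Let $d_0$ be the norm of the difference of $(a_-,E,\eta_0\phi,X_1,\dots,X_5)$. Let $m$ be the maximum of $\alpha$ and of all past values of $|d_+|$ and $d_0$. As long as both shuttles are parked, Theorem \ref{theo-red}(i) gives
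$$|d_+'-\Lambda d_+-\alpha\chi|\le\eta_1m,\qquad d_0'\le\eta_1m,$$
where $\eta_1$ is as small as we wish if $\eta_0$, and then $b$, are small. Indeed, $a_-$ is contracted, the factor $\eta_0$ makes the coupling to $\phi$ small, and $E$ and the $X_i$ move at rates $O(b^2)$.

By Gronwall's lemma, $m\le\frac32d_+$ at the end of the pulse. As long as $m\le2d_+$, we have $d_+'\ge\Lambda d_+/2\ge d_0'$. So this inequality persists, and $d_+$ grows exponentially.

It follows that, before $t_1+M$, the shuttle can only leave through $a_+=\eta_0$. For $\alpha=\alpha_0$ it does so within a time $O(N'|\log\nu|)=o(M)$. For $\alpha=0$ it does not leave. The exit time is continuous in $\alpha$, by transversality. Since $\phi'\approx1$, we find an interval of amplitudes on which the shuttle leaves before $t_1+M$, and on which the exit value of $\phi\in\RR$ varies by at least a multiple of $M$.

\medskip\noindent{\bf Step 2: departure.}
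At the exit, $r-r_0\approx\eta_0$, $p_r\approx\eta_0$, and $L=2e+O(\eta_0^{5/2})$. Up to $r=b^{-1/2}$, $L$ changes by $O(b)$, and \eqref{radial} holds with an error $O(b)$. Thus $p_r$ stays bounded below, and the shuttle reaches $r=b^{-1/2}$. Let $\vartheta$ be the argument of $p$ at that moment. Since $\phi'=O(r^{-2})$, it differs from the exit value of $\phi$ by a bounded amount. So $\vartheta$ makes many full turns as $\alpha$ varies.

We restrict to an interval on which $\vartheta$ stays within $\pi/40$ of the chosen diagonal, and takes both extreme values. Straight rays in these directions stay at distance greater than one from the other vortices near the departure height, and from all periodic copies. Along them, $|\nabla v|$ decays like the inverse square of the distance, and then exponentially. By \eqref{dipole}, $p$ changes by $O(b^{3/2})$ over a vertical distance $2M$. From then on it is constant up to $o(1)$, by Theorem \ref{theo-red}(v), until the shuttle is within $2M$ of the height of $X_k$. The approach, up to the moment when the two heights differ by one, changes $p$ by $O(b^2)$. By \eqref{shuttleE}, $|p|=b(1+O(\sqrt b))$ throughout.

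At that moment, the horizontal position of the shuttle relative to $X_k$, lifted to $\RR$, is
$$(z_k-z_j)\big(\cot\vartheta+O(\sqrt b)\big)+O(M).$$
Since $|z_k-z_j|\ge M^2/2$, it sweeps a large number of periods as $\alpha$ varies. We choose a copy of $X_k$ in the middle of this range.

\medskip\noindent{\bf Step 3: capture.}
We now use the scaled variables centered at this copy. Let $L_0$ be the value of $L$ when the heights differ by one. It is continuous in $\alpha$, and takes values of both signs of size at least $1/b$. We restrict to an interval on which $L_0$ runs from $-K_1$ to $K_1$, where $K_1$ is a large constant independent of $b$.

The shuttle is then within distance $2$ of $X_k$, and heads towards it. Its radial velocity is below $-\frac12$ until $r$ equals a constant $r_1\gg K_1$. During this time, $L$ changes by $O(\int b^2r\,dr)=O(1)$, with a constant independent of $K_1$. So we can restrict further, in such a way that the value of $L$ at $r=r_1$ runs from $2e-\eta_2$ to $2e+\eta_2$. Here $\eta_2$ is small in terms of $\eta_0$, and independent of $b$.

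The corresponding orbits of \eqref{Kepler} all enter the block, and the two extreme ones leave it in finite time, through opposite faces. For small $b$ the same is true of our solutions. Consider the amplitudes for which the shuttle leaves through $a_+=\eta_0$ less than $T_k$ after entering, and those for which it does so through $a_+=-\eta_0$. These two sets are nonempty, disjoint and relatively open. They cannot cover an interval, and any other amplitude has the required properties.
\end{proof}

\section{Proof of the main results}\label{sec-end}

\begin{proof}[Proof of Theorem \ref{theo-main}]
Fix $N$. Initially we place the shuttle in the block of $X_3$, with $a_-=E=0$, so that \eqref{shuttleE} holds. As in Step 3 above, we can choose $a_+$ so that it stays parked during a time $T_3$. Then $|Q_k|\le2\kappa^2b$ at $t=0$.

We apply Proposition \ref{prop-transfer} repeatedly, along the tour
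$$3\to4\to5\to4\to3\to2\to3 .$$
Each transfer starts as soon as the shuttle is parked, except for $3\to2$. We make two kinds of choices.

\emph{Directions.} A flight crosses one line, and changes the corresponding $Q_k$ by $\pm\kappa^2p_1$, where $b/2\le|p_1|\le b$. We choose the diagonal so that this change has the sign opposite to that of $Q_k$.

\emph{Times.} Before the transfer $3\to2$, we wait for a time between $1/\eps$ and $CM/\eps$, until $z_1=3M$ and $\xi$ has the sign that $\eps^2-\cE$ had on arrival. This is possible by Lemma \ref{lem-street}(i), since $T_3\gg M/\eps$. The two flights and the stop at $X_2$ then take a time $O(M^2)$, during which $z_1=3M+o(1)$. So the conditions on visits hold. The shuttle comes down and goes back up, hence $b\le[p_2]\le2b$. By Lemma \ref{lem-street}(ii), $\cE$ changes by an amount $\approx\eps^{5/2}b$, with the chosen sign.

A tour lasts $O(\delta/\sqrt\mu)$. By (R), all other changes of $Q_k$ and $\cE$ during a tour are $O(\delta^{1/3})=O(\eps^{10})$, which is much smaller than these corrections. By induction,
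$$|Q_k|\le3\kappa^2b,\qquad|\cE-\eps^2|\le C\eps^{5/2}$$
at all times, with $C$ independent of the number of tours. In particular \eqref{B0} holds at each departure. After finitely many transfers, we obtain an admissible solution of \eqref{delay} on $[0,t_0/2]$.

Let $u$ be given by Theorem \ref{theo-red}(ii), define $u^\nu$ by \eqref{scaling}, and set
$$\tau_\nu=\tau_0/U_+^2\approx\nu^{1/4}\eps^{2+K/2}M^{-1}.$$
The initial thickness and energy are $O(\ell M^2)$, where $\ell\approx\nu^{1/2}\eps^{-K}$. So (ii) and the bounds on $\tau_\nu$ hold if $a$ is small. For small $a$ we also have $\ell M^2=o(\tau_\nu t)$ when $t\ge\nu^{1/4-\eta}$.

Under the scaling, the drag is divided by $U_+^2$ and the dissipation rate by $U_+^3$. The cores dissipate $O(\ell)$ in total. Since $c/U_+\to\frac34$, the first two relations in (iii) follow from \eqref{average}. The third then follows from \eqref{relative}.

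Between the street and the core of $X_5$, the mean velocity of $u$ is at most $2+o(1)$. By \eqref{heights}, $\ell z_5\sim\frac94\tau_\nu t$. This gives (iv).

Finally, the scaling multiplies the $C^k$ norm of the force by at most $\ell^{-k-1}$. The numbers $a$ and $\tau_\nu$ do not depend on $N$. So we may let $N$ tend to infinity slowly enough as $\nu\to0$, which gives (i) and preserves the other conclusions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
We apply Theorem \ref{theo-main} with a small $\eta'\le\eta/6$. Let $T^\nu\approx\nu^{4\eta'}$ be the inverse of an integer, let $\nu'=\nu/T^\nu$, and consider
$$u^{\nu'}\Big(\frac t{T^\nu},\frac x{T^\nu},\frac z{T^\nu}\Big).$$
This is a solution with viscosity $\nu$, and its force is still $O(\nu^\infty)$. The thickness and all the terms of \eqref{relative} are multiplied by $T^\nu$. The initial thickness and energy are thus at most $T^\nu(\nu')^{1/2-\eta'}=O(\nu^{1/2+\eta'})$. At time $T^\nu$, the four quantities are at least a constant times $T^\nu(\nu')^{1/4+\eta'}$, hence at least a constant times $\nu^{1/4+5\eta'}$.
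\end{proof}

\end{document}
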